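\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{definition}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Cor}[equation]{Corollary}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Def}[equation]{Definition}
\newtheorem{Pro}[equation]{Proposition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbf{R}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\inj}{\operatorname{inj}}

\begin{document}

\title[Linear growth of the injectivity radius]
{Embedded minimal surfaces whose injectivity radius grows linearly}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\setcounter{section}{-1}
\section{Introduction}

This paper concerns embedded minimal surfaces in $\RR^3$ that are simply
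connected on every ball whose radius is a fixed small fraction of its
distance to the origin. Nothing is assumed about their genus or area. We
show that a complete surface of this kind has finite topology. This proves
the Injectivity Radius Growth Conjecture of Meeks, P\'erez and Ros, which is
among the open problems listed in \cite{MeP}.

The main results are the next two theorems.

\begin{Thm}\label{t:main}
A complete connected embedded minimal surface $M\subset\RR^3$ has finite
topology if and only if there is $\lambda>0$ so that
\begin{equation}\label{e:inj}
\inj_M(x)\geq\lambda\,|x|\quad\text{for all }x\in M .
\end{equation}
\end{Thm}

By \cite{Co}, \cite{MeR1} and \cite{BB}, such a surface therefore has finite
total curvature or is asymptotic to a helicoid.

Theorem \ref{t:main} comes from a compactness theorem. An embedded minimal
surface $\Sigma$ in an annulus centered at $0$, not necessarily connected or
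proper, is \emph{$\delta$-simple} if the following holds. Whenever the
closure of $B_{\delta|x|}(x)$ lies in the annulus, each component of
$\Sigma\cap B_{\delta|x|}(x)$ is a disk with compact closure in $\Sigma$.
Condition \eqref{e:inj} implies this for some $\delta>0$; see Appendix
\ref{s:app}.

\begin{Thm}\label{t:lam}
Let $\Sigma_i$ be $\delta$-simple in $B_{R_i}\setminus\overline{B_{r_i}}$,
where $r_i\to0$ and $R_i\to\infty$.
\begin{enumerate}
\item If the curvatures are uniformly bounded on compact subsets of
$\RR^3\setminus\{0\}$, then a subsequence converges to a lamination that
extends to a minimal lamination of $\RR^3$.
\item If they are not, and each $\Sigma_i$ is proper in its annulus, then a
subsequence converges to a foliation by parallel planes, away from $0$ and
from a single line perpendicular to the planes. The curvature blows up along
this line.
\end{enumerate}
\end{Thm}

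Applying (1) to finite unions of leaves gives a removable singularity theorem.

\begin{Cor}\label{c:rem}
A minimal lamination of $\RR^3\setminus\{0\}$ whose leaves satisfy
\eqref{e:inj}, with one $\lambda>0$, extends to a minimal lamination of $\RR^3$.
\end{Cor}

Shrinking a catenoid illustrates (1), and shrinking a helicoid illustrates
(2). Two other examples show what the hypotheses are for. Riemann's examples
can degenerate to a foliation with two singular lines while staying simply
connected on balls of a fixed size, so linear growth cannot be replaced by a
positive lower bound. The disks of \cite{CM4} converge in the punctured unit
ball to a lamination that does not extend across $0$, so $R_i\to\infty$ is
needed.

For disks in balls, (2) is the lamination theorem of Colding and Minicozzi
\cite{CM2}, with the straightness of the singular curve due to Meeks
\cite{Me}; planar domains and bounded genus were treated in \cite{CM6}. The
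closest earlier work is that of Meeks, P\'erez and Ros. They proved
\cite{MPR1} that quadratic decay of the curvature makes an isolated
singularity removable and forces finite total curvature. In \cite{MPR2},
\cite{MPR3} they described limits of surfaces that are locally simply
connected off a countable set. When the genus is bounded, their limits have
no singularities and at most two singular lines of convergence. When it is
not, their description leaves open nonflat leaves of infinite genus that
spiral onto a plane. To our knowledge, Theorem \ref{t:main} was known only
for finite genus. We rule out these leaves for $\delta$-simple surfaces.

We follow the plan of \cite{CM2}. There the one-sided curvature estimate
confines the singular set to cones, and a second step, Lemma I.1.10, shows
that the singular set cannot stop at a plane. That step rests on a
properness theorem for one spiral staircase \cite{CM3}; \cite{CM6} handles
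two. With no bound on the genus, a limit plane may carry infinitely many
staircases of either handedness. The key result of this paper, Theorem
\ref{t:nostop}, is that the singular set still cannot stop.

Here is an outline of its proof. If the singular set stopped at $\{x_3=0\}$,
then the leaf above would resemble an infinite cyclic cover of the plane,
branched at the feet of the staircases. Its height would be a positive
harmonic function that tends to zero down the sheets. For a true cyclic cover
of a recurrent surface, bounded harmonic functions are constant by a theorem
of Lyons and Sullivan \cite{LS}. Our leaf has no symmetry and need not be
recurrent, so we estimate the energy of the logarithm of the height instead,
as in \cite{Mo}. We work with $N$ sheets over a disk of radius $e^T$. For the
right $N=N(T)$, the energy is too small to let the height vary much along a
sheet. On the other hand, the staircases force a large energy if the height
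drops by a large factor from the top sheet to the bottom one. The pitch of
the staircases is unknown, but the part very near their axes carries almost
no flux and can be ignored.

Part \ref{p:1} recalls the results that we quote and deduces Theorem
\ref{t:main} from Theorem \ref{t:lam}. Part \ref{p:2} describes a limit near
one of its planes, and Part \ref{p:3} proves the key result. Part \ref{p:4}
treats planes through the origin, where staircases may accumulate, and proves
Theorem \ref{t:lam}.

We write $x=(z,x_3)\in\CC\times\RR$ and $P_0=\{x_3=0\}$. Balls in $\RR^3$ and
disks in $\CC$ are $B_r(x)$ and $D_r(z)$, with the center omitted when it is
$0$. Embedded means injectively immersed, and $A$ is the second fundamental
form. The \emph{slope} of a surface at a point is the tangent of the angle
between its normal and the vertical. A helicoid of \emph{pitch} $\sigma$ is
congruent to $(u\cos\theta,u\sin\theta,\sigma\theta)$; on its axis,
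$|A|=\sqrt2/\sigma$.

\numberwithin{section}{part}
\renewcommand{\thepart}{\Roman{part}}

\part{The proof of Theorem \ref{t:main} assuming Theorem \ref{t:lam}}\label{p:1}

\section{Limits and local models}

We use three results on embedded minimal disks whose boundaries lie in the
boundary of the ball in question. The first and third are consequences of the
one-sided curvature estimate.
\begin{enumerate}
\item[(A)] (\cite{CM2}, Corollary 0.4.) There are $c,\epsilon>0$ so: If two
disjoint disks in $B_{cr}$ both meet $B_{\epsilon r}$, then $|A|\leq1/r$ on
both of them in $B_{\epsilon r}$.
\item[(B)] (\cite{CM1}, Theorem 0.2.) Given $\epsilon>0$, there are
$C_1,C_2$ so: If a disk in $B_R$ passes through $0$ and
$\sup_{B_r}|A|\geq2C_1/r$, then, after a rotation, it contains a $2$-valued
graph over $D_{R/C_2}\setminus D_{2r}$ that has gradient at most $\epsilon$
and lies in $\{|x_3|\leq\epsilon|z|\}$.
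\item[(C)] (\cite{CM2}, Corollary I.1.9.) There is $\delta_0>0$ so: If a disk
in $B_{2R}$ contains such a graph over $D_R\setminus D_r$, with
$\epsilon\leq\delta_0$, then its part in
$(B_{R/2}\setminus B_{2r})\cap\{|x_3|<\delta_0|z|\}$ consists of
multi-valued graphs with gradient at most $1$.
\end{enumerate}

Fix $\delta$, and let $\Sigma_i$ be as in Theorem \ref{t:lam}. Set
\[
\rho_i(x)=\sup\{s\leq|x|/2:\ |A|\leq1/s\text{ on }\Sigma_i\cap B_s(x)\}.
\]
This function is $1$-Lipschitz, and it is positive by (A). After passing to a
subsequence, $\rho_i\to\rho$ locally uniformly in $\RR^3\setminus\{0\}$. The
\emph{singular set} is $\cS=\{x\neq0:\rho(x)=0\}$. Off $\cS\cup\{0\}$, a
further subsequence converges to a minimal lamination $\cL$ (\cite{CM2},
Proposition B.1). We call $\cL$, together with $\rho$ and $\cS$, a
\emph{limit}. A \emph{plane of $\cL$} is a plane $P$ such that
$P\setminus(\cS\cup\{0\})$ is a union of leaves.

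Limits are preserved by rotations and dilations about $0$. By a diagonal
argument, any sequence of limits has a subsequence converging to a limit, and
planes converge to planes. We use this compactness freely.

Suppose that $x_i\to x\neq0$, $s_i\to0$ and $\rho_i(x_i)\leq s_i$. Then
$(\Sigma_i-x_i)/s_i$ consists of disks in larger and larger balls, and by (A)
only one of them meets a given compact set. By \cite{CM2}, \cite{Me} and
\cite{MeR1} (see also Theorem 2.2 of \cite{MPR3}), a subsequence converges to
one of two \emph{local models}:
\begin{itemize}
\item a helicoid, with smooth convergence of multiplicity one;
\item a foliation by parallel planes, with smooth convergence away from a
perpendicular line along which the curvature blows up.
\end{itemize}
In both cases the model has an \emph{axis}. The usual point-picking argument
produces helicoids arbitrarily close to any point where the curvature blows up.

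We also use two theorems of Meeks, P\'erez and Ros. The first is contained in
the case $W=\{0\}$ of Theorem 1.5 of \cite{MPR2}, which applies to any
sequence of embedded minimal surfaces with locally positive injectivity
radius off a closed countable set $W$.

\begin{Thm}\label{t:planes}
(\cite{MPR2}.) Each point of $\cS$ lies on a plane of $\cL$. A leaf that is
not contained in a plane of $\cL$ is not a limit leaf, and the convergence to
it has multiplicity one.
\end{Thm}

In particular, $\cL$ is a properly embedded surface in the complement of $0$
and of its planes.

\begin{Thm}\label{t:quad}
(\cite{MPR1}.) A minimal lamination of $B_r\setminus\{0\}$ on which
$|x|\,|A|$ is bounded extends to a minimal lamination of $B_r$. A complete
embedded minimal surface on which $|x|\,|A|$ is bounded has finite total
curvature.
\end{Thm}

A plane of $\cL$ fixes the direction of the local models at all smaller scales.

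\begin{Lem}\label{l:vert}
If $x_i,s_i$ are as above and $x$ lies on a plane $P$ of $\cL$, then the axis
of the local model is perpendicular to $P$.
\end{Lem}

\begin{proof}
Fix a small $\epsilon<\delta_0$. There are $y_i\in\Sigma_i\cap B_{2s_i}(x_i)$
with $|A|(y_i)\geq1/(2s_i)$. By (A), the disk through $y_i$ is the only one
that comes near $x$. Apply (B) to it, centered at $y_i$, with $r=Cs_i$ and
$C$ large. We get $2$-valued graphs, over planes with normals $v_i\to v$,
reaching from the scale $Cs_i$ to a fixed scale. At its inner boundary the
graph is close to the local model. Hence $v$ makes an angle $O(\epsilon+1/C)$
with the axis.

The graphs converge to a piece of a leaf, which by (C) is disjoint from
$\cS$. This piece cannot cross $P$. Since it surrounds $x$ and lies in the
$\epsilon$-cone about $v^\perp$, the angle between $v$ and the normal of $P$
is $O(\epsilon)$. Let $C\to\infty$ and then $\epsilon\to0$.
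\end{proof}

\section{Proof of Theorem \ref{t:main}}

\begin{proof}
(of Theorem \ref{t:main}). One direction is Lemma \ref{l:converse}. For the
other, assume \eqref{e:inj}, so that $M$ is $\delta$-simple by Lemma
\ref{l:simple}. Part (1) of Theorem \ref{t:lam}, applied to the constant
sequence, bounds the curvature of $M$ near $0$. Thus $\inj_M$ has a positive
lower bound, and $M$ is proper by \cite{MeR2}.

For $M$, or for any limit, set
$\beta(r)=\max_{|x|=r}|x|/\rho(x)\in[2,\infty]$. If $\beta$ is bounded for
$M$, then $M$ has finite total curvature by Theorem \ref{t:quad}, and we are
done. So suppose that $\beta(r_i)\to\infty$ for some $r_i\to\infty$.

We claim that $\beta(r)\to\infty$ as $r\to\infty$. If not, then for some
$B>2$ there is a first $R_i>r_i$ with $\beta(R_i)=B$. By Theorem \ref{t:lam},
each limit of $M/r_i$ has a singular line, and this line meets every sphere
of radius at least $1$. Hence $R_i/r_i\to\infty$. A limit of $M/R_i$
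therefore has $\beta\geq B$ on $(0,1]$ and $\beta(1)=B$. If it has a singular
line, then the line misses the closed unit ball. So in both cases of Theorem
\ref{t:lam} the curvature of this limit is bounded near $0$. Then
$\beta(r)=2$ for small $r$, a contradiction.

It follows that every limit of $M/r$, as $r\to\infty$, is a foliation whose
singular line passes through $0$. Set
\[
\cA=\{x\in M:\rho(x)|A|(x)\geq0.99\},\qquad
F(x)=|x|+\tfrac12\dist(x,\cA).
\]
On a helicoid of pitch $\sigma$, the set where $\rho|A|\geq0.99$ contains the
axis and lies within $\sigma/5$ of it. When rescalings of $M$ converge to a
foliation, the rescaled sets $\cA$ converge to the singular line.

Call $x\in M$ \emph{regular} if some unit vector $e\in T_xM$ satisfies
\begin{equation}\label{e:reg}
\langle e,x/|x|\rangle+\tfrac12\langle e,v\rangle>0
\end{equation}
for every unit vector $v$ pointing to $x$ from a nearest point of $\cA$. If
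$x\in\cA$, we require this for all unit $v$. We show that any divergent
sequence $x_i\in M$ has a regular subsequence.

If $\rho(x_i)/|x_i|$ stays away from zero, rescale by $|x_i|$. In the limit
$x_i$ lies off the singular line. Take $e$ to point straight away from that
line. The first term of \eqref{e:reg} has a nonnegative limit and the second
tends to $1/2$.

Otherwise, pass to the local model at the scale $\rho(x_i)$. By Lemma
\ref{l:vert}, $x_i/|x_i|$ converges to a direction of its axis. Suppose that
the model is a foliation, or a helicoid with $x_i$ at distance at least
$\sigma/2$ from the axis. Take $e$ to point straight away from the axis. The
first term tends to $0$ and the second is at least $1/4$ for large $i$. In
the remaining case take $e$ tangent to the helix through $x_i$. The first
term is then at least $0.8$ for large $i$. This proves \eqref{e:reg} in all
cases.

Thus all points outside a compact set are regular. As in \cite{GS}, a
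partition of unity gives a vector field there along which the proper function
$F$ increases at a locally uniform rate. Its flow shows that the complement
of a compact set in $M$ is a product, so $M$ has finite topology.
\end{proof}

\part{Columns standing on a plane}\label{p:2}

\section{A limit near one of its planes}

Let $\eta>0$ be small. A \emph{column} over an interval of heights is a pair
of $\eta^2$-Lipschitz functions $\zeta(s)\in\CC$ and $\sigma(s)\geq0$ with
the following two properties.
\begin{itemize}
\item If $\sigma(s)=0$, then $(\zeta(s),s)\in\cS$.
\item If $\sigma(s)>0$, move $(\zeta(s),s)$ to the origin and dilate by
$1/\sigma(s)$. In $B_{2/\eta}$ the lamination is then a single normal graph,
of $C^4$ norm at most $\eta^2$, over a helicoid of pitch $1$ about the
$x_3$-axis. The curve given by $\zeta$ is the set where its normal is
horizontal.
\end{itemize}
That curve is the \emph{axis} of the column, and the set
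$\{|z-\zeta(x_3)|\leq\sigma(x_3)/\eta\}$ is its \emph{core}. Note that
\begin{equation}\label{e:cross}
\text{an axis can meet a horizontal plane of $\cL$ only at a point of $\cS$.}
\end{equation}

In the next definition $P$ is a horizontal plane of $\cL$, and $x_3$ is the
distance from $P$ on one chosen side.

\begin{Def}\label{d:stair}
Let $a\geq0$, $\gamma>0$ and $\ell(z)=a+|z|$. The set
$\cW=\{0<x_3<\gamma\ell(z)\}$ is a \emph{staircase region} if there are
$\delta_1>0$ and a possibly empty set of points $p_j\in\CC$, with
$\ell(p_j)>0$, so that:
\begin{enumerate}
\item $|p_i-p_j|\geq\delta_1\ell(p_j)$ for $i\neq j$.
\item There is a column $(\zeta_j,\sigma_j)$ over $(0,2\gamma\ell(p_j))$ with
$\zeta_j(s)\to p_j$ and $\sigma_j(s)\to0$ as $s\to0$.
\item Outside the cores, $\cW$ is disjoint from $\cS$ and the leaves have
slope at most $2\eta$.
\end{enumerate}
\end{Def}

\begin{Pro}\label{p:wedge}
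Given $\eta>0$, there is $\gamma>0$ so: If $P$ is a horizontal plane of a
limit $\cL$ and $a=\dist(0,P)$, then $\cW$ is a staircase region on each side
of $P$. The $p_j$ are the points of $\cS\cap P$, and $\delta_1$ depends only
on $\delta$.
\end{Pro}

\begin{proof}
Let $\Sigma_i\to\cL$. We claim that, for $\gamma$ small, the following hold
on each compact subset of $\{\dist(x,P)<10\gamma|x|\}$ once $i$ is large.
\begin{enumerate}
\item[(a)] Near any point of $\Sigma_i$ with horizontal normal, such points
form the axis of a column, with $\sigma=\sqrt2/|A|\leq\eta^2|x|$.
\item[(b)] Any point with slope larger than $2\eta$ lies in the core of one
of these columns.
\item[(c)] Two axis points at the same height are at least $2\delta_1|x|$ apart.
\end{enumerate}

Suppose that (a) or (b) fails for a sequence $\gamma\to0$. Dilate the
offending points to have norm $1$. We get a new sequence of surfaces, and
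points $x_i$ on them of slope at least $2\eta$, which converge to a point $x$
on a horizontal plane of a limit. Because of the slope, $x$ is singular. By
Lemma \ref{l:vert}, the local model at the scale $\rho_i(x_i)$ has a vertical
axis. It is not a foliation, for then $x_i$ would be at distance $1$ from the
axis and its slope would tend to $0$. So it is a helicoid, and (a) and (b)
hold for large $i$ after all.

For (c), let $\delta_1\to0$ as well. Use the local model at the larger of two
scales: $\rho_i(x_i)$ and the distance between the two points. Both points
converge to its vertical axis, at the same height. So their distance is
$o(\rho_i(x_i))$ and the model is a helicoid, where the points with
horizontal normal form a single curve. This proves the claim.

By (a), each axis is nearly vertical and continues across the whole range of
heights. By (c), the axes are locally finite in number. A subsequence of the
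columns converges by the Arzel\`a--Ascoli theorem. The convergence is smooth
where $\sigma>0$, and $\sigma=0$ on $P$ by \eqref{e:cross}. Outside the
limiting cores, (b) bounds the slope and hence the curvature. The proposition
follows, after adjusting the constants to pass from $|x|$ to $\ell$.
\end{proof}

In particular $\cS\cap P$ is discrete in $P\setminus\{0\}$. Two planes of
$\cL$ therefore cannot cross, so all planes of $\cL$ are parallel. From now
on they are horizontal.

\begin{Lem}\label{l:harnack}
Let $\cW$ be a staircase region.
\begin{enumerate}
\item At points of $\cL$ with $0<x_3<\gamma\ell/2$ and
$|z-\zeta_j|\geq2\sigma_j/\eta$ for all $j$,
\[
|\nabla x_3|\leq C\,x_3\big/\min\{\ell(z),\ \min\nolimits_j|z-\zeta_j(x_3)|\}.
\]
\item Given $\xi>0$, if $\eta$ is small enough, then there is $\gamma'>0$ so that
\[
|z-p_j|\,|\nabla x_3|\leq\xi\,x_3\quad\text{whenever}\quad
0<x_3\leq|z-p_j|\leq\gamma'\ell(p_j).
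\]
\end{enumerate}
Here $C$ and $\gamma'$ depend only on $\eta,\gamma,\delta_1$ and $\xi$.
\end{Lem}

\begin{proof}
In (1), the slope bound continues the leaf as a graph over a disk whose
radius is comparable to the minimum. The graph cannot touch $P$, so the
gradient estimate for positive solutions applies.

In (2), let $r=|z-p_j|$ and fix a large $D$. Below height $2r$, the $j$-th
core lies within $4\eta r$ of $p_j$. So if $\eta$ and $\gamma'$ are small,
the leaf continues as a multi-valued graph over a square of side $2D$ in the
coordinates $(\log|z-p_j|,\arg(z-p_j))$. Its height is a positive solution of
a uniformly elliptic equation in divergence form. The Harnack and H\"older
estimates bound its oscillation on the central unit square by
$CD^{-\alpha}x_3$, for some $\alpha>0$. The gradient estimate now gives (2).
\end{proof}

We fix a small $\eta_0$ for which (2) holds with $\xi=1/2$. Unless stated
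otherwise, $\eta=\eta_0$.

\section{Counting the sheets}\label{s:count}

In this section $\cW$ is a staircase region with $a>0$ and at least one
column, and $\cS$ misses a slab $\{0<x_3<\epsilon\}$. After decreasing
$\epsilon$ and dilating, the slab is $\{0<x_3<2\}$, and $\gamma a$, $\gamma'a$
and $\delta_1a$ are all large. Let $L$ be the part of $\cL$ in the slab. By
\eqref{e:cross}, no plane of $\cL$ lies in the slab. So $L$ is properly
embedded there, by Theorem \ref{t:planes}.

We straighten the axes by replacing $z$ with
\[
z-\sum\nolimits_j\chi_0(|z-p_j|)\,(\zeta_j(x_3)-p_j),
\]
where $\chi_0$ is a cutoff equal to $1$ on $[0,1]$ and to $0$ beyond $2$.
This change of coordinates preserves $x_3$ and is $C\eta^2$-close to the
identity in $C^1$. The $j$-th axis is now the vertical segment over $p_j$.
For $z\notin\{p_j\}$, the points of $L$ over $z$ are called \emph{sheets}.

\begin{Lem}\label{l:sheets}
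The heights of the sheets over a point are discrete in $(0,2)$ and accumulate
at $0$. Along a path that avoids the $p_j$, a sheet continues until it
reaches height $2$, and all sufficiently low sheets continue to the end.
There are signs $q_j=\pm1$ so that a small positively oriented loop about
$p_j$ moves each low sheet $2q_j$ places down.
\end{Lem}

\begin{proof}
Cut $L$ along the axes, and replace each $p_j$ by its circle of directions.
Because the cores are close to helicoids, $z$ becomes a local homeomorphism
of surfaces with boundary. Over a direction at $p_j$ lie the points of the
axis at which the horizontal tangent line of $L$ has that direction. There is
one in each half-turn of the column. Since $\sigma_j(s)\leq\eta^2s$, the
half-turns accumulate at height $0$. One circuit of the circle moves such a
point through a full turn, that is, by two places.

Start at such a point, of height $s$, and lift the ray from $p_j$ in the
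given direction. The height stays below $2s$ until $|z-p_j|$ exceeds it.
After that it grows at most like $|z-p_j|^{2/3}$, by Lemma
\ref{l:harnack}(2). It cannot reach $0$, by Lemma \ref{l:harnack}(1). Hence
each boundary point has a neighborhood over which $L$ has sections of
arbitrarily small height. Continuing these by Lemma \ref{l:harnack}(1), the
same is true of every point. Between two sections, $z$ is a finite covering
because $L$ is proper. The lemma follows.
\end{proof}

This proof is local. So when $a=0$, its conclusions still hold for the
sufficiently low sheets over any compact subset of
$\CC\setminus(\{0\}\cup\{p_j\})$.

By (1) of Definition \ref{d:stair}, each dyadic annulus contains a bounded
number of the $p_j$. We can therefore define a closed harmonic $1$-form by
\begin{equation}\label{e:omega}
\omega=\frac1\pi\,\mathrm{Im}\sum\nolimits_j\frac{q_j\,dz}{z-p_j}.
\end{equation}
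On $D_1(p_j)$ it differs from $(q_j/\pi)\,d\arg(z-p_j)$ by a form that is
bounded uniformly in $j$.

\begin{Lem}\label{l:level}
There is a locally Lipschitz function $\kappa:L\to\RR$ with $d\kappa=\omega$
off the axes, which increases by $1$ from each sheet to the next lower one.
The sets $\{|z|\leq R,\ x_3\leq1,\ \kappa\leq N\}$ are compact. For $N\geq1$
and each $j$,
\begin{equation}\label{e:core}
\int_{\text{$j$-th core}\,\cap\,\{|\kappa|\leq N\}}
\left(1+|\nabla\kappa|^2\right)\leq CN .
\end{equation}
\end{Lem}

\begin{proof}
Number the sheets over one point by consecutive integers, increasing
downward. Extend $\kappa$ along paths on the low sheets by integrating
$\omega$, and then upward by counting sheets. This is well defined, because
the period $2q_j$ of $\omega$ equals the shift in Lemma \ref{l:sheets}. Half
a circuit about $p_j$ carries a point of the axis through one half-turn. So
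the values from the two sides of the axis agree.

The compactness follows from the low sections in the proof of Lemma
\ref{l:sheets}. Finally, $\kappa$ changes by $1$ per half-turn of a column. A
half-turn of the core has area at most $C\sigma_j^2$, and
$|\nabla\kappa|\leq C/\sigma_j$ on it. This gives \eqref{e:core}.
\end{proof}

\part{The singular set does not stop}\label{p:3}

\section{Nearby singular points}

\begin{Thm}\label{t:nostop}
Let $\cW$ be a staircase region with $a>0$ and at least one column. Then
$\cS$ meets $\{0<x_3<\epsilon\}$ for every $\epsilon>0$.
\end{Thm}

\begin{proof}
Suppose not, and use the notation of Section \ref{s:count}. Translate
horizontally so that all $|p_j|\geq3$. Then $|p_i-p_j|\geq\delta_2|p_j|$ for
some $\delta_2>0$. Normalize $\kappa$ to take integer values over $0$. Set
$t_j=\log|p_j|$ and $d(z)=\min\{1+|z|,\dist(z,\{p_j\})\}$, and define
\[
n(T)=\#\{t_j\leq T\},\qquad Q(t)=\sum_{t_j<t}q_j,\qquad
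\Lambda(T)=\sum_{t_j\leq T}t_j+\int_0^TQ^2\,dt .
\]
Each unit interval contains a bounded number of the $t_j$. So, for $T\geq1$,
\begin{equation}\label{e:crude}
n(T)\leq CT,\qquad n(T)^2\leq C\Lambda(T),\qquad\Lambda(T)\leq CT^3 .
\end{equation}
Constants may depend on $L$, but not on the parameters $T,N,\epsilon$ below.

\emph{Step 1: the size of $\omega$.} For $|z|=e^t\geq1$, expanding
\eqref{e:omega} gives
\[
|\omega|\leq\frac{C}{|z|}\Big(|Q(t)|+\sum_je^{-|t-t_j|}\Big)
+\sum_{|t-t_j|<1}\frac{C}{|z-p_j|}.
\]
Hence, for $0<r\leq1$ and large $T$,
\begin{equation}\label{e:sizeomega}
\int_{\{|z|\leq e^T,\ d\geq r\}}|\omega|^2
\leq C\,\Lambda(T+1)+C\,n(T+1)\log(1/r).
\end{equation}

\emph{Step 2: an energy bound.} For $0<\epsilon<1$ let
$f=\log(\min\{x_3,1\}+\epsilon)$. For $1\leq N\leq T^3$ let
\[
\phi=\psi(\kappa/N)\,\chi(T^{-1}\log|z|).
\]
Here $\psi$ is a cutoff equal to $1$ on $[-3,3]$ and to $0$ outside $[-4,4]$,
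and $\chi$ is equal to $1$ on $(-\infty,2]$ and to $0$ beyond $3$. By Lemma
\ref{l:level}, the vector field
\[
\phi^2\Big(\frac1{x_3+\epsilon}-\frac1{1+\epsilon}\Big)_+\nabla x_3
\]
has compact support in $L$. Since $x_3$ is harmonic, the divergence theorem gives
\[
E:=\int_L\phi^2|\nabla f|^2\leq2\int_L\phi\,|\nabla\phi|\,|\nabla f| .
\]
Let $L'$ be the set of points outside the cores with $d<T^{-10}$. We use
$|\nabla f|\leq1/\epsilon$ on $L'$ and the Cauchy--Schwarz inequality
elsewhere, and get
\[
E\leq4\int_{L\setminus L'}|\nabla\phi|^2+\frac4\epsilon\int_{L'}|\nabla\phi| .
\]
Outside the cores, $z$ is locally bi-Lipschitz, and at most $8N+1$ sheets
over any point meet the support of $\phi$. The integral over $L'$ is
therefore at most $Cn(4T)(T^{-10}+NT^{-20})$, which tends to $0$. For the
other integral we use \eqref{e:sizeomega} outside the cores and
\eqref{e:core} inside them. The result is
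\begin{equation}\label{e:energy}
E\leq C\,\frac NT+C\,\frac{\Lambda(4T)+n(4T)\log T}{N}+o(1),
\end{equation}
where $o(1)\to0$ as $T\to\infty$ with $\epsilon$ fixed.

\emph{Step 3: the choice of $T$ and $N$.} If $\Lambda$ is bounded, take
$N=\sqrt T$. Then $E\to0$, so $f$ is locally constant on $L$, which is false.

So $\Lambda$ is unbounded. Either there are infinitely many $p_j$, or $Q$ is
eventually a nonzero integer. In both cases $\Lambda(T_0)\geq T_0/2$ for some
arbitrarily large $T_0$. By \eqref{e:crude}, there is a first $T$ of the form
$4^mT_0$ with $\Lambda(4T)\leq4^4\Lambda(T)$. Thus there are arbitrarily
large $T$ with
\begin{equation}\label{e:goodT}
\Lambda(T)\geq T/2,\qquad\Lambda(4T)\leq4^4\Lambda(T).
\end{equation}
For such $T$ we have $n(4T)\log T\leq n(4T)^2+\log^2T\leq C\Lambda(T)$. Set
\[
N=\big\lceil K\sqrt{T\Lambda(T)}\,\big\rceil ,
\]
where the constant $K\geq1$ is fixed in the next step. For large $T$ we have
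$N\leq T^3$, and \eqref{e:energy} becomes
\begin{equation}\label{e:energy2}
E\leq C\,N/T .
\end{equation}

\emph{Step 4: $f$ varies little along a sheet.} Let
$\cB=\{|z|\leq e^{T+1},\ d\geq1\}$ and $z\in\cB$. Join $0$ to $z$ by a chain
of at most $CT$ disks $D_i=D_{d(z_i)/10}(z_i)$ with $d(z_i)\geq1$. Choose
them so that each center lies in the middle half of the previous disk, and so
that the doubled disks have bounded overlap. (Go outward, passing around the
$p_j$, and then radially toward the nearest $p_j$.) Since $\omega$ is
harmonic, its integral along any part of the chain is at most
\[
C\sum_i\Big(\int_{2D_i}|\omega|^2\Big)^{1/2}\leq C\sqrt{T\Lambda(T)},
\]
by \eqref{e:sizeomega} and \eqref{e:goodT}. Fix $K$ so that this is at most $N/2$.

For each integer $k$, let $f_k$ be the value of $f$ along the chain on the
sheet where $\kappa=k+\int_0^{\,\cdot}\omega$. Where there is no such sheet,
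set $f_k=\log(1+\epsilon)$. Sheets appear and disappear only at height $2$,
so $f_k$ is Lipschitz. By Lemma \ref{l:harnack}(1), its oscillation on each
$D_i$ is at most $C$. If $|k|\leq2N$, then $\phi=1$ on this sheet, so
\[
\sum_{|k|\leq2N}\sum_i\int_{D_i}|\nabla f_k|^2\leq CE\leq CN/T .
\]
Hence each of the intervals $[-2N,-N]$ and $[N,2N]$ contains a $k$ for which
the inner sum is at most $C/T$. For these two values, the Poincar\'e and
Cauchy--Schwarz inequalities along the chain give
\[
|f_k(z)-f_k(0)|\leq C+C\sqrt T\Big(\sum_i\int_{D_i}|\nabla f_k|^2\Big)^{1/2}\leq C_1 .
\]
When $T$ is large, $f_k(0)\geq0$ for $k\leq-N$ and
$f_k(0)\leq\log(2\epsilon)$ for $k\geq N$. Since the sheets are ordered by
$\kappa$, over all of $\cB$ we obtain
\begin{equation}\label{e:topbottom}
\begin{aligned}
f&\geq m_+:=-C_1&&\text{where }\kappa\leq-3N,\\
f&\leq m_-:=\log(2\epsilon)+C_1&&\text{where }\kappa\geq3N .
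\end{aligned}
\end{equation}
Take $\epsilon$ so small that $m_-<m_+$.

\emph{Step 5: the energy of the drop.} Let $g=\max\{m_-,\min\{f,m_+\}\}$, and
let $\alpha$ be the sum of $dg$ over all sheets. This is a closed $1$-form on
$\cB$. By \eqref{e:topbottom}, only the sheets with $|\kappa|\leq3N$
contribute. So
\begin{equation}\label{e:upper}
\int_{\cB}|\alpha|^2\leq CNE\leq CN^2/T\leq CK^2\Lambda(T).
\end{equation}

If a loop shifts the sheets by $m$ places, then the sum telescopes, and the
period of $\alpha$ is $\pm m(m_+-m_-)$. We apply this to two families of
circles in $\cB$.
\begin{itemize}
\item The circles $|z-p_j|=r$ with $t_j\leq T$ and
$1\leq r\leq\delta_2|p_j|/3$. Here $|m|=2$.
\item The circles $|z|=e^t$ with $0\leq t\leq T$ that miss all the disks
$D_1(p_j)$. Here $|m|=2|Q(t)|$.
\end{itemize}
The excluded values of $t$ contribute a bounded amount to $\int Q^2$, since
they lie in intervals of length $Ce^{-t_j}$ about the $t_j$. Within each
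family the circles are disjoint. Applying the Cauchy--Schwarz inequality on
each circle and integrating, we get for large $T$ that
\[
\int_{\cB}|\alpha|^2\geq c\,(m_+-m_-)^2\,\Lambda(T),
\]
with $c>0$. Together with \eqref{e:upper}, this bounds
$m_+-m_-=\log(1/2\epsilon)-2C_1$ independently of $\epsilon$. Taking
$\epsilon$ small, and then $T$ large, gives a contradiction.
\end{proof}

\section{Half-spaces that contain a singular point}

\begin{Cor}\label{c:half}
Let $\cL$ be a limit with horizontal planes. If $\cS$ meets $\{x_3>0\}$, then
$\cL$ is the foliation by horizontal planes in this half-space, and
$\cS\cap\{x_3>0\}$ is a single vertical half-line.
\end{Cor}

\begin{proof}
Let $H=x_3(\cS)\cap(0,\infty)$. By Theorem \ref{t:planes}, each $h\in H$ is
the height of a plane of $\cL$. Suppose that $h_i\in H$ converge to $h>0$.
Then $\{x_3=h\}$ is a plane of $\cL$. For large $i$, the singular points at
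height $h_i$ lie in one of its staircase regions, so it has a column and
$h\in H$. Thus $H$ is closed in $(0,\infty)$. By Proposition \ref{p:wedge}
and Theorem \ref{t:nostop}, each point of $H$ is a limit of points of $H$
from both sides. So $H=(0,\infty)$, and the half-space is foliated by planes.

By \eqref{e:cross}, near each singular point $\cS$ is now the axis of a
column. Since $\eta$ in Proposition \ref{p:wedge} is arbitrary, the axis is
vertical. Hence $\cS$ is a union of vertical half-lines. Two of them would
violate (1) of Definition \ref{d:stair} on a high enough plane.
\end{proof}

\part{Planes through the origin and the proof of Theorem \ref{t:lam}}\label{p:4}

\section{Half-spaces without singular points}

Throughout this section $\cL$ is a limit, $P_0$ is a plane of $\cL$, and
$\cS\cap\{x_3>0\}=\emptyset$.

\begin{Pro}\label{p:oneside}
$\cS\cap P_0=\emptyset$, and the leaves in $\{x_3\geq0\}$ extend across $0$
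as a lamination.
\end{Pro}

This follows from Lemmas \ref{l:isolated} and \ref{l:noacc} below. A
\emph{blow-up} of $\cL$ is a limit of $\cL/r_i$ with $r_i\to0$.

\begin{Lem}\label{l:noblow}
No blow-up of $\cL$ has a singular point in $\{x_3>0\}$.
\end{Lem}

\begin{proof}
Set $b(r)=r/\rho(0,0,r)$. If the lemma fails, then Corollary \ref{c:half}
gives $r_i\to0$ with $b(r_i)\to\infty$. Fix a large $B$. We first find a
limit $\cL'$ that satisfies the assumptions of this section and has $b\geq B$
on $(0,1]$.

If $b\geq B$ near $0$, then a dilation of $\cL$ will do. Otherwise there is a
first $R_i>r_i$ with $b(R_i)=B$, and $R_i\to0$. By Corollary \ref{c:half},
the positive $x_3$-axis is singular in every limit of $\cL/r_i$. So
$R_i/r_i\to\infty$, and a limit $\cL'$ of $\cL/R_i$ has $b\geq B$ on $(0,1]$
and $b(1)=B$. If $\cL'$ had a singular half-line above $P_0$, then
$b(1)<\infty$ would keep it off the $x_3$-axis. This would give $b(r)=2$ for
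small $r$. Hence $\cL'$ has no singular point above $P_0$.

Now let $x_3\geq0$ and $0<|x|\leq1/2$. As $B\to\infty$, every limit of
$\cL'/|x|$ is foliated by planes above $P_0$, and its singular set there is
the positive $x_3$-axis. By Proposition \ref{p:wedge} and \eqref{e:cross}, it
has no singular point on $P_0$. In particular $x/|x|$ converges to a point on
a horizontal plane. This is all that was used to prove (a)--(c) in
Proposition \ref{p:wedge}.

So, for $B$ large, $\cL'$ has exactly one column in the upper half of
$B_{1/2}$. Its axis runs into $0$, where $\sigma$ tends to $0$, and the slope
outside its core is at most $2\eta$. Also, $\cL'$ has no singular point in
$P_0\cap B_{1/2}$. Combine this with Proposition \ref{p:wedge} for
$|z|\geq1/4$ and decrease $\gamma$. We get a staircase region with $a=1$, one
of whose columns stands at $0$. By Theorem \ref{t:nostop}, $\cL'$ has
singular points above $P_0$, a contradiction.
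\end{proof}

\begin{Lem}\label{l:isolated}
Proposition \ref{p:oneside} holds if $\cS\cap P_0$ does not accumulate at $0$.
\end{Lem}

\begin{proof}
Near $0$ there are no columns in the staircase region of Proposition
\ref{p:wedge}. So $|x|\,|A|$ is bounded there on
$\{0\leq x_3\leq\gamma|z|/2\}$. By Lemma \ref{l:noblow}, it is also bounded
near $0$ on $\{x_3\geq\gamma|z|/2\}$. Theorem \ref{t:quad} then extends the
leaves in $\{x_3\geq0\}$ across $0$.

As $P_0$ is a leaf of the extension, the leaves just above $0$ have small
slope. After decreasing $\gamma$, we thus have a staircase region with $a=1$
whose columns stand on $\cS\cap P_0$. By Theorem \ref{t:nostop}, there are no
columns.
\end{proof}

\begin{Lem}\label{l:noacc}
$\cS\cap P_0$ does not accumulate at $0$.
\end{Lem}

\begin{proof}
Suppose that it does, and let $\cS\cap P_0=\{p_j\}$. We will show that the
low sheets grow almost linearly in $|z|$, and that this is impossible.

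\emph{Step 1: there are columns on every small scale.} We claim that, for
some $C$, each annulus $\{r\leq|z|\leq Cr\}$ with $r$ small contains a $p_j$.
Otherwise, blow up at the outer ends of longer and longer gaps. By
Proposition \ref{p:wedge}, the blow-up has a singular point on the unit
circle of $P_0$ and none in the punctured unit disk. By Lemma \ref{l:noblow},
it has none above $P_0$. This contradicts Lemma \ref{l:isolated}.

Consequently, every blow-up has columns arbitrarily far from $0$. By
\eqref{e:cross} and Lemma \ref{l:noblow}, it has no plane above $P_0$.

\emph{Step 2: counting sheets.} Choose a curve $z(t)$, for $t\leq t_0$, with
$|z(t)|=e^t$, $|z'(t)|\leq Ce^t$ and $\dist(z(t),\{p_j\})\geq e^t/C$. For each
$\theta>0$ we have:
\begin{equation}\label{e:few}
\text{at most $C_\theta$ sheets over $z(t)$ have height in
$[\theta e^t,\gamma e^t/2]$.}
\end{equation}
Otherwise some blow-up would have a limit leaf, or a leaf of higher
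multiplicity, above $P_0$. By Theorem \ref{t:planes}, it would have a plane
there.

Let $u_k(t)$ be the heights of the sheets over $z(t)$, numbered by
consecutive integers, decreasing in $k$ and continuous in $t$. Fix a small
$\gamma_0$, and let $k(t)$ be the least $k$ with $u_k(t)\leq\gamma_0e^t$. By
Lemma \ref{l:harnack}(1) and \eqref{e:few},
\begin{equation}\label{e:lip}
|(\log u_k)'(t)|\leq C\ \text{ for }k\geq k(t),\qquad
|k(t)-k(t')|\leq C(1+|t-t'|).
\end{equation}
For the same reasons, a loop about $0$ on the scale $e^t$ shifts the low
sheets by a bounded number of places.

Next we show that
\begin{equation}\label{e:subexp}
\log u_{k(t)+m}(t)=t+o(m)\quad\text{as $m\to\infty$, uniformly in $t$.}
\end{equation}
The upper bound is clear. For the lower bound, take $\xi>0$ and a $p_j$ with
$|p_j|$ comparable to $e^t$. Apply Proposition \ref{p:wedge} with $\eta$ so
small that Lemma \ref{l:harnack}(2) holds for this $\xi$. Over the circle of
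radius $r=\gamma'|p_j|$ about $p_j$ there is a spiral descending to $P_0$, by
Lemma \ref{l:sheets}. Followed upward, it reaches height $r$, since the
sheets are discrete. Below that height it changes by a factor of at most
$e^{C\xi}$ per turn. Continuing its low sheets to $z(t)$ changes their
heights by a factor bounded in terms of $\xi$. So at least
$(C\xi)^{-1}\log(1/\theta)-C_\xi$ sheets over $z(t)$ have height in
$[\theta e^t,\gamma_0e^t]$. As $\xi$ is arbitrary, \eqref{e:subexp} follows.

\emph{Step 3: a contradiction.} Let $T$ be large, let $J=[-2T,-T]$, and
renumber so that $k(-T)=0$. By \eqref{e:lip}, there is an integer $N$
comparable to $T$ with $|k(t)|\leq N/2$ on $J$. By \eqref{e:subexp},
\[
\log u_k(t)=t+o(T)\qquad\text{for }t\in J\text{ and }N\leq k\leq2N+2 .
\]
Average over $t\in J$ and $N\leq k\leq2N$. The average of $(\log u_k)'$ is
$1-o(1)$, and the average of the positive quantity $\log(u_k/u_{k+2})$ is
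$o(1)$. By \eqref{e:lip}, a definite proportion of the pairs $(k,t)$ have
$(\log u_k)'(t)\geq1/2$. So there are pairs $(k_i,t_i)$ with
$t_i\to-\infty$ and $k_i-k(t_i)\to\infty$ such that
\begin{equation}\label{e:pick}
(\log u_{k_i})'(t_i)\geq1/2,\qquad u_{k_i}(t_i)/u_{k_i+2}(t_i)\to1 .
\end{equation}
By \eqref{e:few}, $e^{-t_i}u_{k_i}(t_i)\to0$.

Dilate by $e^{-t_i}$. After passing to a subsequence, the sets
$\{0\}\cup\{p_j\}$ converge to a closed countable set $Z\neq\{0\}$. For each
integer $m$, divide the height of sheet $k_i+m$ by the height of sheet $k_i$
at the base point $z(t_i)$. By Lemma \ref{l:harnack}(1), these functions
converge on the universal cover of $\CC\setminus Z$ to positive harmonic
functions $U_m$.

We have $U_0\geq U_1\geq U_2$, with equality at the base point by
\eqref{e:pick}. Hence $U_0=U_1=U_2$. A loop about a nonzero point of $Z$
takes $U_m$ to $U_{m\pm2}$, so all the $U_m$ coincide. A loop about $0$ also
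shifts $m$ by a finite amount. Thus $U_0$ descends to a positive harmonic
function on $\CC\setminus Z$. Since $Z$ is closed and countable, $U_0$
extends to a positive superharmonic function on $\CC$, and so is constant.
This contradicts the first part of \eqref{e:pick}.
\end{proof}

\section{Proof of Theorem \ref{t:lam}}

\begin{proof}
(of Theorem \ref{t:lam}). Pass to a subsequence that converges to a limit
$\cL$. In case (2), choose it so that $\cS\neq\emptyset$.

\emph{Case (1).} Here $\cS=\emptyset$. By Theorem \ref{t:quad}, it suffices
to bound $|x|\,|A|$ near $0$. If a plane of $\cL$ passes through $0$, apply
Proposition \ref{p:oneside} on both sides of it.

Otherwise, by Theorem \ref{t:planes}, $\cL$ is a properly embedded surface in
a punctured ball. Let $m(r)=\int_{\cL\cap\partial B_r}|x^T|$. The divergence
theorem gives
$m(r)-m(r')=2\operatorname{Area}(\cL\cap B_r\setminus B_{r'})$, and then the
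coarea formula gives $m'\geq2m/r$. Hence
$\operatorname{Area}(\cL\cap B_r)\leq Cr^2$. By monotonicity, the area ratios
of $\cL$ are uniformly bounded in the balls $B_s(x)$ with $s\leq|x|/2$ and
$|x|$ small. If $|x|\,|A|$ were unbounded, point-picking would give a
helicoid as a local model. The area ratios of a helicoid are unbounded, so
this is impossible.

\emph{Case (2).} By Theorem \ref{t:planes}, $\cL$ has planes, which we take
to be horizontal. By Proposition \ref{p:oneside}, $\cS$ is not contained in
$P_0$. After a reflection it meets $\{x_3<0\}$. By Corollary \ref{c:half},
this half-space is foliated by planes and contains one singular vertical
half-line. In particular $P_0$ is a plane of $\cL$.

Suppose that $\cS$ misses $\{x_3>0\}$. By Proposition \ref{p:oneside}, the
half-line ends at $0$, and the leaves in $\{x_3\geq0\}$ extend across $0$.
Choose $r$ small and $h$ much smaller. Then the leaves that meet
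$\Gamma=\{|z|=r,\ |x_3|\leq h\}$ have small slope there, and those above
$P_0$ contain graphs over $\overline{D_r}$ of positive height.

For large $i$, the set $\Sigma_i\cap\Gamma$ consists of arcs that are locally
graphs over the circle. Take one through a point near height $-h/2$. It goes
around a single column, so it does not close up after one turn. Since
$\Sigma_i$ is embedded, the arc is a monotone spiral. Since $\Sigma_i$ is
proper, it rises to height $h$. Its points at height $h/2$ subconverge to a
point on one of the graphs over $\overline{D_r}$. That graph is a compact
disk disjoint from $\cS\cup\{0\}$. So for large $i$ the arc bounds a nearby
graph in $\Sigma_i$, and is closed. This is a contradiction.

Both half-spaces are therefore foliated, each with one singular half-line. If
either half-line ends at a point $p\neq0$, then $p\in\cS\cap P_0$. By
Proposition \ref{p:wedge} and \eqref{e:cross}, the other half-line then also
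ends at $p$. So the two half-lines always lie on one line. The same argument
shows that $P_0$ contains no other singular point.
\end{proof}

\appendix
\renewcommand{\thesection}{\Alph{section}}

\section{The injectivity radius and simple surfaces}\label{s:app}

\begin{Lem}\label{l:simple}
Given $\lambda>0$, there is $\delta>0$ so that every embedded minimal surface
satisfying \eqref{e:inj} is $\delta$-simple.
\end{Lem}

\begin{proof}
Proposition 1.1 of \cite{CM5} gives $\delta'>0$ with the following property.
If the intrinsic ball of radius $R$ about $y$ is a disk in the interior of an
embedded minimal surface, then the component of $y$ in $B_{\delta'R}(y)$ lies
in the intrinsic ball of radius $R/2$. That component has compact closure,
and it is a disk by the convex hull property. We may assume $\lambda\leq1$.
Take $R=\lambda|y|/2$ and $\delta=\delta'\lambda/10$. For
$y\in B_{\delta|x|}(x)$ we have $B_{\delta|x|}(x)\subset B_{\delta'R}(y)$,
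and the convex hull property gives the lemma.
\end{proof}

\begin{Lem}\label{l:converse}
A complete connected embedded minimal surface $M$ of finite topology
satisfies \eqref{e:inj} for some $\lambda>0$.
\end{Lem}

\begin{proof}
By \cite{CM5}, $M$ is proper. If the lemma fails, then there are points $x_i$
diverging in $M$ with $\inj_M(x_i)/|x_i|\to0$. Since the curvature is
nonpositive, there is a simple noncontractible geodesic loop at $x_i$ of
length $2\inj_M(x_i)$. For large $i$ it lies in $B_{|x_i|/2}(x_i)$ and in an
annular end, and it generates the fundamental group of that end.

If $M$ has one end, then the loop bounds a compact domain containing a fixed
point of $M$. This violates the convex hull property. If $M$ has more than
one end, then by \cite{Co} the end is a graph with small gradient over the
exterior of a disk. The loop is then too short to go around that disk.
\end{proof}

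\end{document}
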